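\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newproof{pf}{Proof}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Asymptotically optimal graceful labellings of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a tree with $m$ edges. Label its vertices with distinct non-negative integers so that the absolute differences along the edges are exactly $1,2,\ldots,m$, and let $\gr(T)$ be the least possible value of the largest label. Then $\gr(T)\geq m$, and the Graceful Tree Conjecture asserts equality. We prove its asymptotic form: $\gr(T)\leq(1+o(1))m$ for all trees. This range was known under a restriction on the maximum degree, and with the differences only required to be distinct. It follows that every large tree has a $\sigma$-labelling in the sense of Rosa, which strengthens the Ringel--Kotzig theorem of Montgomery, Pokrovskiy and Sudakov. Most labels are drawn near random \emph{attractors}, loosely modelled on a device introduced by Przyby{\l}o for sum distinguishing colourings, and are then made distinct by a matching theorem of Kahn.
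\end{abstract}

\maketitle

\section{Introduction}

\subsection{Origins}
In 1963 Ringel~\cite{Ringel} conjectured that $K_{2m+1}$ decomposes into copies of any given tree with $m$ edges. Kotzig suggested that the cyclic shifts of a single copy should suffice. Rosa~\cite{Rosa} expressed this in terms of labellings.

By a \emph{labelling} of a tree $T=(V,E)$ we mean an injection $\varphi:V\to\mathbb{Z}$. The \emph{difference} of an edge $uv$ is $|\varphi(u)-\varphi(v)|$. Let $|E|=m$ and suppose that the labels lie in $\{0,\ldots,2m\}$. Then $\varphi$ is a \emph{$\rho$-labelling} if for each $d\in\{1,\ldots,m\}$ one of $d$ and $2m+1-d$ is a difference. It is a \emph{$\sigma$-labelling} if the differences are exactly $1,\ldots,m$. A $\sigma$-labelling with labels in $\{0,\ldots,m\}$ is called \emph{graceful}. Each notion is stronger than the preceding one, and the first is equivalent to a cyclic decomposition of $K_{2m+1}$. See~\cite{ElZanati,Gallian} for surveys.

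\begin{conjecture}[The Graceful Tree Conjecture~\cite{Rosa}]\label{GTC}
Every tree has a graceful labelling.
\end{conjecture}

\subsection{Relaxations of the Graceful Tree Conjecture}
For large trees, the weakest of Rosa's three requirements was met by Montgomery, Pokrovskiy and Sudakov. Ringel's conjecture for large $m$ was also proved by Keevash and Staden~\cite{KS}.

\begin{theorem}[\cite{MPS}]\label{MPSTh}
Every sufficiently large tree has a $\rho$-labelling.
\end{theorem}

Another relaxation keeps the labels $0,\ldots,m$ and maximises the number of distinct differences. Rosa and \v{S}ir\'a\v{n}~\cite{RS} obtained about $5m/7$ of them, and Letzter, Pokrovskiy and Williams~\cite{LPW} obtained $(1-o(1))m$.

A third one asks for distinct differences and minimises the range of the labels. Van Bussel~\cite{VB} showed that $\{0,\ldots,2m-\mathrm{diam}(T)\}$ always suffices for such a \emph{range-relaxed} labelling. Adamaszek, Allen, Grosu and Hladk\'y reached the asymptotically correct range for trees without very large degrees.

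\begin{theorem}[\cite{AAGH}]\label{AAGHTh}
For every $\varepsilon>0$ there is $c>0$ such that every sufficiently large tree with $m$ edges and maximum degree at most $cm/\log m$ has a labelling with labels in $[0,(1+\varepsilon)m]$ and pairwise distinct differences.
\end{theorem}

To our knowledge, it has remained open whether this holds for all trees, and whether all large trees have $\sigma$-labellings.

\subsection{Main Objective and Tools}
Let $\gr(T)$ be the least $K$ such that $T$ has a labelling with labels in $\{0,\ldots,K\}$ and differences exactly $1,\ldots,m$. Conjecture~\ref{GTC} says that $\gr(T)=m$. We prove that $\gr(T)\leq(1+o(1))m$ for all trees, see Theorem~\ref{main} below. This answers both questions above and contains Theorems~\ref{MPSTh} and~\ref{AAGHTh}, neither of which is used in the proof. Conjecture~\ref{GTC} itself is not settled here.

Our attractors are loosely modelled on those in Przyby{\l}o's work on neighbour sum distinguishing colourings~\cite{Prz1,Prz2}. There, random attractors pull the vertex sums towards well scattered values. A known colouring theorem then removes the collisions inside short classes of colours, and a few colours kept in reserve resolve the remaining conflicts.

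We also borrow from the papers on trees. Placing adjacent vertices in mirror-image intervals appears in~\cite{AAGH}, and combining intervals with hypergraph matchings appears in~\cite{LPW}. From~\cite{MPS} we take the division into three kinds of trees, the use of leaves and bare paths for finishing, and the idea of reserving matching sets of labels and differences for the neighbours of a vertex of huge degree.

We use two external results. The first is Kahn's fractional version of the Frankl--R\"odl--Pippenger theorem; see also the survey~\cite{Survey}.

\begin{theorem}[\cite{Kahn}]\label{KahnTh}
For every $K$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let the edges of a hypergraph have size at most $K$ and carry non-negative weights. Suppose that the edges containing any one vertex have total weight at most $1$, and those containing any two distinct vertices have total weight at most $\delta$. Then there is a matching whose size is at least $1-\varepsilon$ times the total weight of all edges.
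\end{theorem}

\begin{theorem}[\textbf{McDiarmid's Inequality}~\cite{McD}]\label{McDTh}
Let $X$ be a function of independent random variables, and suppose that changing the $i$-th variable changes $X$ by at most $c_i$. Then for $t>0$,
$$\Pr(|X-\mathbb{E}X|\geq t)\leq 2\exp\Big(-2t^2\big/\sum_i c_i^2\Big).$$
\end{theorem}

Intervals are sets of integers. Labels may be negative, as they can all be shifted at the end. A labelling of some of the vertices is \emph{proper} if the edges with both ends labelled have distinct differences, all in $[1,m]$. A proper labelling of all of $T$ thus uses each of $1,\ldots,m$ exactly once. We write $a\ll b$ when $a$ is sufficiently small in terms of $b$.

\section{General Proof Idea}
We remove a small set $R$ of vertices, cutting $T$ into pieces of bounded size, and give $R$ labels close to $0$. Each piece then draws two attractors, one for each of its bipartition classes, and every vertex is labelled near its attractor. The attractors are coupled so that the difference of each edge is almost uniform on a prescribed band, while the labels are spread slightly more thinly. Theorem~\ref{KahnTh} converts this into a proper labelling of almost all pieces. It uses almost the whole band of differences and avoids a well distributed set $F$ of spare labels.

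We do this twice. Most pieces receive positive labels and large differences, and a small family receives negative labels and the smallest differences. Between the two bands lies an untouched interval $\Pi$, the \emph{pool}.

The few differences missed outside $\Pi$ are placed one at a time, using labels from $F$. What remains of $\Pi$ is then placed all at once on leaves, or on paths of length two, set aside for this purpose. A sorting argument keeps their labels distinct. Trees in which nearly all vertices are leaves are handled directly.

\section{Main Probabilistic Lemma}
Let $T$ have $m$ edges, let $k\geq2$ and put $r=\lceil35m/k\rceil$. A \emph{$k$-frame} is a set $R\subset V$ with $|R|\leq7m/k$, together with a proper labelling $\varphi:R\to[-r,r]$, such that:
\begin{itemize}
\item[(F1)] every component of $T-R$, called a \emph{piece}, has at most $k$ vertices and is joined to $R$ by one or two edges; if there are two, they end at distinct vertices of the piece which are at even distance;
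\item[(F2)] the differences of the edges inside $R$ are at most $r$;
\item[(F3)] if $w\in R$ has degree $D$ in $T$, then $|\varphi(w)|\leq20m/D$.
\end{itemize}
The \emph{edges of a piece} include those joining it to $R$. So a piece has at most $k+1$ edges, and at least as many edges as vertices. Its \emph{$A$-vertices} form the bipartition class containing the neighbours of $R$, and the others are its \emph{$B$-vertices}. A \emph{trimmed piece} is a piece from which some (possibly no) leaves of $T$ not adjacent to $R$ have been deleted.

\begin{lemma}\label{mainlemma}
Fix $k\geq2$, $\eta\in[0,\frac1{10}]$ and $\beta\geq0$, and let $m$ be sufficiently large. Let $\cP$ be a family of disjoint trimmed pieces of a $k$-frame, with $e\geq m/k$ edges and $n_B$ $B$-vertices in total, where $3\beta m\leq\eta n_B$. Let $S\in[0,m]$. Then there are a set $F$ of positive integers and a labelling of some members of $\cP$, which contain all but at most $3m/k$ of the $e$ edges, such that:
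\begin{itemize}
\item[(I)] the new labels are distinct, avoid $F$ and lie in $(r,\,2S+(1+4\eta)e+4r]$;
\item[(II)] the edges of the labelled members have distinct differences, lying in $(S,\,S+e+4r]$;
\item[(III)] for every interval $J\subseteq[1,2m]$ and every $d\in[0,m]$, at least $\beta^2|J|-o(m)$ integers $x\in J$ satisfy $x,x+d\in F$.
\end{itemize}
\end{lemma}

\begin{pf}
Implicit constants in this proof may depend on $k$. Let $N\in\{e,e+1\}$ be even.

\smallskip\emph{Hubs.}
For $w\in R$ let $n(w)$ be the number of edges from $w$ to members of $\cP$. As $\sum_w n(w)\leq m$, for some $\theta\in\{(10k)^{-j}:2\leq j\leq k^2+1\}$ the vertices with
\begin{equation}\label{medium}
m^{1-10k\theta}<n(w)\leq m^{1-\theta}
\end{equation}
have $\sum n(w)\leq m/k^2$. Put
$$\delta=m^{-\theta},\qquad L=\lceil m^{2\theta}\rceil,\qquad \Lambda=2\lceil\sqrt m\,\rceil.$$
The vertices $w_1,\ldots,w_h$ with $n(w_i)>m^{1-\theta}$ are the \emph{hubs}. We have $h\leq m^\theta$, and $|\varphi(w_i)|\leq20m^\theta$ by (F3). An edge from $w_i$ to a member of $\cP$, and also its end in that member, are \emph{tied} to $w_i$. All other vertices and edges of the members are \emph{free}. Let $\nu_i=n(w_i)/N$ and $\nu=\sum_i\nu_i$.

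Discard the members adjacent to a vertex satisfying (\ref{medium}); they have at most $2m/k$ edges. Then discard those adjacent to a non-hub $w$ with $|\varphi(w)|<L$; there are at most $2Lm^{1-10k\theta}=o(m)$ of these. Call the remaining family $\cP'$.

\smallskip\emph{Attractors.}
Let $\sigma=\lceil2\eta N\rceil$. For a member $P$ of $\cP$ draw $u\in[1,N]$ uniformly and put $a=S+2r+u$. Define $\tau$ and $b$ by one of two rules, chosen independently of $u$.
\begin{itemize}
\item With probability $1-\eta$: if $u\leq N/2$, let $\tau=N+1-2u$ and $b=a+(S+r+\tau)$. Otherwise let $\tau=2u-N$ and $b=a-(S+r+\tau)$.
\item With probability $\eta$: draw $s\in(\sigma,2\sigma]$ uniformly. Let $\tau=u$ if $u\leq s$, and $\tau=N+s+1-u$ otherwise. Let $b=a+(S+r+\tau)$.
\end{itemize}
The numbers $a$ and $b$ are the attractors of $P$. Each $A$-vertex $v$ is labelled $a+\xi_v$ and each $B$-vertex $v$ is labelled $b+\xi_v$, where the $\xi_v$ are independent and uniform on $[1,\Lambda]$.

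Under either rule $u\mapsto\tau$ is a permutation of $[1,N]$, so $\tau$ is uniform. An edge inside $P$ has difference $S+r+\tau+\zeta$, where $|\zeta|<\Lambda$ and, by symmetry, $\zeta$ is independent of $\tau$. An edge $vw$ with $w\in R$ has difference $a+\xi_v-\varphi(w)$. Hence each difference, and each label of an $A$-vertex, takes any given value with probability at most $1/N$.

Under the first rule $b$ equals $2S+3r+N+1-u$ or $r+N-u$, so it is uniform on $N$ distinct values in $[r,2S+3r+N]$. Under the second rule there are two possibilities.
\begin{itemize}
\item If $u\leq s$, then $b=2S+3r+2u\leq2S+3r+N$. Since $\Lambda$ is even, this contributes at most $\eta/(2N)$ to the probability that $b+\xi_v$ takes a given value.
\item If $u>s$, then $b=2S+3r+N+s+1$, which exceeds all previous values by more than $\Lambda$. Each such value has probability at most $\eta/\sigma\leq1/(2N)$.
\end{itemize}
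So the label of a $B$-vertex takes any given value with probability at most $(1-\eta/2)/N$. The formulas also show that all labels and differences lie in the intervals given in (I) and (II).

\smallskip\emph{A weighted hypergraph.}
The \emph{items} of $P\in\cP'$ are its vertices and its free edges, at most $2k+1$ in all. Their \emph{values} are their labels and differences. Call a pair of items \emph{rigid} if it consists of a vertex and a free edge joining it to $R$. By (F1):
\begin{itemize}
\item[$(*)$] in every non-rigid pair of items, one of the values has the form $\pm\xi_v+\text{const}$ once all other variables are fixed, for some $\xi_v$ on which the other value does not depend.
\end{itemize}
The intervals $(jL,(j+1)L]$, $j\geq0$, are called \emph{blocks}. An outcome for $P$ is \emph{good} if the values of the items lie in pairwise distinct blocks, and the difference of each tied edge lies in the same block as the label of its tied end. The values of a rigid pair differ by at least $L$, by the choice of $\cP'$. Together with $(*)$ and the bound on $|\varphi(w_i)|$, this shows that the outcome is good with probability $1-O(L/\Lambda+m^\theta/L)=1-o(1)$.

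Define a hypergraph whose \emph{nodes} are the members of $\cP'$, the pairs $(z,i)$ with $z\in[1,5m]$ and $i\in[0,h]$, and the integers $d\in[1,5m]$. (We may assume $k\geq 100$, so that all values are at most $5m$; for smaller $k$ replace $5m$ by $100m$.) A good outcome for $P$ gives a hyperedge consisting of:
\begin{itemize}
\item the node $P$;
\item the node $(z,0)$ for each label $z$ of a free vertex;
\item the node $(z,i)$ for each label $z$ of a vertex tied to $w_i$;
\item the difference $d$ of each free edge.
\end{itemize}
The weight of a hyperedge is the probability of obtaining it. The \emph{load} of a node, or of a pair of nodes, is the total weight of the hyperedges containing it.

Each $P$ has load $1-o(1)$. There are at most $N-\nu N$ free edges and at most as many free vertices. All $B$-vertices are free, and $\eta n_B/(2N)\geq\beta$. Therefore
\begin{equation}\label{loads}
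\mathrm{load}(z,i)\leq\nu_i\ \ (i\geq1),\qquad \mathrm{load}(z,0)\leq1-\nu-\beta,\qquad \mathrm{load}(d)\leq1-\nu,
\end{equation}
and these three bounds are non-negative.

Every pair of nodes has load $O(m^{-10k\theta})$. Indeed, a pair containing some $P$ has load $O(1/N)$. For any other pair, $(*)$ shows that the $O(m)$ non-rigid pairs of items contribute at most $1/(N\Lambda)$ each. A rigid pair $\{v,vw\}$ contributes to the nodes $(z,0)$ and $d$ only if $\varphi(w)=z-d$. This determines the non-hub $w$, so rigid pairs contribute at most $m^{1-10k\theta}/N$ in total.

\smallskip\emph{Reserving blocks.}
Give each block independently a \emph{type} from $\{0,1,\ldots,h,\star\}$, with probabilities
$$p_i=(1-\delta)\nu_i\ \ (i\geq1),\qquad p_\star=(1-\delta)\beta,\qquad p_0=\delta+(1-\delta)(1-\nu-\beta).$$
Let $F$ be the union of the blocks of type $\star$. The count in (III) has expectation at least $p_\star^2|J|$, and one block affects it by at most $2L$. So (III) holds with probability $1-o(1)$, by Theorem~\ref{McDTh} and the union bound.

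A node $(z,i)$ \emph{survives} if the block of $z$ has type $i$. A node $d$ survives if its block has type $0$ or $\star$. Every node $P$ survives. Let $p(x)$ be the probability that the node $x$ survives. Then $p(x)\geq\delta/2$, and $\mathrm{load}(x)\leq p(x)/(1-\delta)$ by (\ref{loads}). Keep only the hyperedges $H$ all of whose nodes survive, and divide their weights by $\prod_{x\in H}p(x)$.

Fix a node $x$ and, unless $x\in\cP'$, fix a type of its block for which it survives. The nodes of a hyperedge other than $P$ lie in distinct blocks. Hence the new load of $x$ has expectation $\mathrm{load}(x)/p(x)$.

Weights increase by a factor $O(m^{(2k+1)\theta})$, and each block carries $O(m^{3\theta})$ nodes. So changing the type of the $j$-th block changes the new load of $x$ by at most some $c_j$, where
$$\max_jc_j=O(m^{(4-8k)\theta}),\qquad\sum_jc_j=O(m^{(2k+1)\theta}).$$
Thus $\sum_jc_j^2=O(m^{-\theta})$. By Theorem~\ref{McDTh}, a deviation of $m^{-\theta/4}$ has probability $\exp(-\Omega(m^{\theta/2}))$.

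There are polynomially many nodes. We may therefore fix the types so that (III) holds, all new loads of nodes are at most $1+o(1)$, and every $P\in\cP'$ has new load $1-o(1)$. The new loads of pairs are $O(m^{(1-8k)\theta})=o(1)$.

Rescale the weights by $1-o(1)$ and apply Theorem~\ref{KahnTh}. Each hyperedge contains exactly one member of $\cP'$, so we obtain a matching covering all but $o(m)$ members. Label these according to the matching.

For each $z$ at most one node $(z,i)$ survives, and none does if $z\in F$. This gives (I). Free edges have distinct differences, lying in blocks of type $0$ or $\star$. Edges tied to $w_i$ have differences in blocks of type $i$, and these are distinct because the labels of their tied ends are. This gives (II). At most $2m/k+o(m)$ edges were lost.
\qed
\end{pf}

\section{Main Result}
\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $m_0$ such that every tree $T$ with $m\geq m_0$ edges satisfies
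$$\gr(T)\leq(1+\varepsilon)m.$$
\end{theorem}

\begin{corollary}
Every sufficiently large tree $T$ with $m$ edges has a $\sigma$-labelling. Consequently both $K_{2m+1}$ and $K_{2m+2}$ minus a perfect matching have cyclic decompositions into copies of $T$.
\end{corollary}

For the corollary, take $\varepsilon=1$ and shift the labelled tree modulo $2m+1$ or $2m+2$.

\section{Proof of the Main Result}
Assume that $\varepsilon\leq1$ and put $\eta=\varepsilon/10$. A vertex is \emph{inner} if it is not a leaf, and it is a \emph{support} if it is adjacent to a leaf. For a constant $\mu=\mu(\varepsilon)>0$, determined in Subsection~\ref{paths}, we distinguish three cases:
\begin{itemize}
\item $T$ has at most $\varepsilon m/200$ inner vertices (Subsection~\ref{few});
\item $T$ has at least $\mu m$ supports (Subsection~\ref{leaves});
\item neither of these holds (Subsection~\ref{paths}).
\end{itemize}
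In each case we find a proper labelling of $T$ whose largest and smallest labels differ by at most $(1+\varepsilon)m$.

\subsection{Elementary Tools}
\begin{observation}\label{sort}
Let $d_1<\cdots<d_n$. If $x_1\leq\cdots\leq x_n$, then the numbers $x_i+d_i$ are distinct. If $x_1\geq\cdots\geq x_n$, then the numbers $x_i-d_i$ are distinct.
\end{observation}

\begin{observation}\label{greedy}
Let $v$ be an unlabelled vertex with at most two labelled neighbours, and let $X$ be a set of candidate labels for $v$. Suppose that at most $n$ elements of $X$ are in use, and that at most $n$ of the differences which they could create are in use. Then at most $5n+1$ candidates cause a repeated label or a repeated difference.
\end{observation}

Indeed, a used difference excludes at most two candidates per neighbour, and at most one candidate is equidistant from the two neighbours' labels. Observation~\ref{greedy} applies to every vertex of a piece when the piece is labelled outwards from a neighbour of $R$.

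\begin{lemma}\label{order}
Given an enumeration $u_1,\ldots,u_n$ of the vertices of a forest, there is an enumeration $v_1,\ldots,v_n$ in which every vertex has at most two earlier neighbours, and $v_i=u_j$ implies $i<2j$.
\end{lemma}

\begin{pf}
Extend the forest to a rooted tree. Call a set \emph{closed} if it contains the lowest common ancestor of any two of its elements. Let $X\neq\emptyset$ be closed, let $u$ be a vertex, and let $w$ be the lowest of the vertices $\mathrm{lca}(u,x)$, $x\in X$. The other vertices of this form belong to $X$, so $X\cup\{w\}$ and $X\cup\{w,u\}$ are closed.

Start with $u_1$. For $j=2,3,\ldots$ append the vertex $w$ corresponding to $u_j$ and then $u_j$, omitting vertices already listed. Every initial segment is closed. A vertex outside a closed set has at most one child in it, and hence at most two neighbours in it.
\qed
\end{pf}

It follows that every set $R$ with $|R|\leq7m/k$ which satisfies (F1) can be made into a $k$-frame. Enumerate $R$ by non-increasing degree in $T$, apply Lemma~\ref{order} to $T[R]$, and give $v_i$ a label in $[1,5i]$ by Observation~\ref{greedy}. A vertex $u_j$ of degree $D$ has $j\leq2m/D$, which gives (F3).

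\subsection{Trees with Few Inner Vertices}\label{few}
Suppose that $T$ has $t\leq\varepsilon m/200$ inner vertices, and put $W=5t$. Let $\ell(v)$ be the number of leaves adjacent to $v$. Enumerate the inner vertices as $u_1,\ldots,u_t$ with $\ell$ non-increasing, and let $v_1=u_1,v_2,\ldots,v_t$ be given by Lemma~\ref{order}.

If $\ell(u_1)\geq W$, label the inner vertices greedily from $[1,W]$ with $\varphi(u_1)=1$. For every unused difference $d\leq W$, give a leaf at $u_1$ the label $1-d$. The remaining differences exceed $W$. By Observation~\ref{sort} they can be assigned to the remaining leaves so that these get distinct labels in $(W,m+W]$. This finishes the labelling.

Suppose now that $\ell(u_1)<W$. Let $Y$ be the shortest initial segment of $u_1,u_2,\ldots$ with $W':=\sum_{v\in Y}\ell(v)\geq W$. Then $W'<2W$. Partition $[1,W']$ into intervals $D_v$, $v\in Y$, with $|D_v|=\ell(v)$.

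Label $v_1,\ldots,v_t$ in turn, keeping the labelling proper. A vertex outside $Y$ gets a label in $[1,W]$. A vertex $v\in Y$ gets a label $x\in[-16W,-1]$ and \emph{reserves} the interval $x-D_v$. We require the reserved intervals to be disjoint from one another and from the labels.

This is possible. If $v=v_i=u_j\in Y$, then $i\ell(v)\leq2j\ell(u_j)\leq2W'$. Properness excludes at most $W$ values of $x$, and at most $W'$ values are already reserved. At most $W'+2i\ell(v)\leq5W'$ values make $x-D_v$ meet an earlier interval or label. In total fewer than $13W$ values are excluded.

All reserved intervals lie in $[-18W,-1]$, and the differences used so far are at most $17W$. We label the leaves in three steps.
\begin{itemize}
\item For $v\in Y$ and every unused $d\in D_v$, give a leaf at $v$ the label $\varphi(v)-d$. Now all of $[1,W']$ is used, and fewer than $t$ leaves at $Y$ remain.
\item Give these leaves the differences $18W+1,18W+2,\ldots$, so that by Observation~\ref{sort} they get distinct labels in $[-35W,-18W)$.
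\item All other leaves have neighbours labelled in $[1,W]$, and all unused differences exceed $W$. Observation~\ref{sort} gives these leaves distinct labels in $(W,m+W]$.
\end{itemize}
The labels span at most $m+36W\leq(1+\varepsilon)m$.

\subsection{Preliminary Labelling}\label{prelim}
The other two cases begin in the same way. We shall have a $k$-frame and two disjoint families $\cP_1,\cP_2$ of trimmed pieces, with $e_1,e_2\geq m/k$ edges respectively. Put
$$W=e_2+6r,\qquad S=m-e_1-4r,\qquad \Pi=(W,S];$$
in both cases $W<S$.

Apply Lemma~\ref{mainlemma} to $\cP_1$ with this $S$, with $\eta$, and with a constant $\beta>0$ specified later. This gives a set $F$, labels in $(r,m+S+4\eta m]$ and differences in $(S,m]$.

Apply the lemma also to $\cP_2$ and the frame $-\varphi$, with $r$ in place of $S$ and $0$ in place of both $\eta$ and $\beta$. Change the signs of the resulting labels. This gives labels in $[-W,-r)$ and differences in $(r,W]$.

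Together with $R$ we obtain a proper partial labelling such that:
\begin{itemize}
\item[(P1)] all labels lie in $[-W,m+S+4\eta m]$, and no element of $F$ greater than $r$ is used;
\item[(P2)] no difference in $\Pi$ is used, and at most $10r+6m/k\leq11r$ differences in $[1,m]\setminus\Pi$ are unused;
\item[(P3)] the unlabelled members of $\cP_1\cup\cP_2$ have at most $r$ edges in total.
\end{itemize}

\subsection{Finishing with Leaves}\label{leaves}
Suppose that $T$ has at least $\mu m$ supports. Put $\beta=\eta\mu/6$, choose
$$1/m\ll1/k\ll\gamma'\ll\gamma\ll\varepsilon,\mu,$$
and let $U=\gamma m$.

\smallskip\emph{The frame.}
Root $T$. Repeatedly select a lowest vertex whose current subtree has more than $k$ vertices, and delete that subtree. The selected vertices and the root form a set of size at most $m/k+1$. Its closure $R'$ under lowest common ancestors is at most twice as large.

Each component of $T-R'$ has at most $k$ vertices. It has one edge going up to $R'$, from its top vertex $u$, and at most one edge going down to $R'$, from a vertex $z$ say. If $z$ exists and $\mathrm{dist}(u,z)\leq1$, add $u$ and $z$ to $R'$. If this distance is odd and at least $3$, add only $z$. The resulting set $R$ satisfies (F1) and $|R|\leq3|R'|\leq7m/k$. Make it into a $k$-frame.

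\smallskip\emph{The families.}
Choose one leaf at each support, and \emph{mark} it if neither it nor its support is in $R$. There are at least $\mu m-|R|$ marked leaves. Call a piece \emph{rich} if it has at least $\mu/2$ times as many marked leaves as edges. The rich pieces contain at least $\mu m/3$ marked leaves. So we can choose two disjoint families of rich pieces, $\cS$ with $U+O(k)$ edges and $\cG$ with $\gamma'm+O(k)$ edges.

Let $\cP_2$ be obtained from $\cS$ by deleting the marked leaves, and let $\cP_1$ consist of all pieces outside $\cS\cup\cG$. Then $e_2\geq U/3$. Of a marked leaf and its support, one is a $B$-vertex, so $\cP_1$ has at least $\mu m/2$ $B$-vertices. Moreover $S\leq2U$, and
$$|\Pi|=m-e_1-e_2-10r\geq\mu U/3,$$
since the marked leaves of $\cS$ are counted in neither $e_1$ nor $e_2$. Take the preliminary labelling of Subsection~\ref{prelim}.

\smallskip\emph{Differences outside the pool.}
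The family $\cG$ has more than $11r$ marked leaves. By (P2) we can assign each unused difference outside $\Pi$ to its own marked leaf of $\cG$.

Let $z_0=(W+S)/2$, and for $i=1,2$ let $K_i$ consist of the integers within $|\Pi|/5$ of $iz_0$. All of them lie in $(r,5U]$. An edge between labels in $K_1$ and $K_2$, or between $K_1$ and $R$, has its difference in $\Pi$.

Now label all pieces of $\cG$ and all pieces missed by the preliminary labelling, including their marked leaves. By (P3) this concerns at most $2\gamma'm$ vertices. Proceed outwards from $R$, giving $A$-vertices labels in $F\cap K_1$ and $B$-vertices labels in $F\cap K_2$. There is one exception. When we reach the support of a leaf with an assigned difference $d$, we choose its label $x\in K_i$ so that $x$ and $x+d$ are unused elements of $F$, and we label that leaf $x+d$.

By (III) there are at least $\beta^2\mu U/10$ candidates at each step. By (P1), (P2) and Observation~\ref{greedy}, only $O(\gamma'm)$ of them are excluded. So the procedure succeeds.

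\smallskip\emph{The rest of the pool.}
The only unlabelled vertices are now marked leaves whose supports have distinct labels $x_1>\cdots>x_n$ in $[-W,-r)$. Exactly $n$ differences $d_1<\cdots<d_n$ are unused, and all lie in $\Pi$. Give the $i$-th leaf the label $x_i-d_i$. These labels are distinct by Observation~\ref{sort}, and they are smaller than $-W$, hence new. All labels lie in $[-4U,\,m+5U+4\eta m]$, as required.

\subsection{Finishing with Paths}\label{paths}
Put $\beta=\eta\varepsilon/2000$. Choose new constants
$$1/k\ll\gamma'\ll\gamma\ll\varepsilon,\qquad k\equiv1\pmod 8,$$
and define $\mu=1/(4k^2)$. Let $m$ be large and $U=\gamma m$. Suppose that $T$ has more than $\varepsilon m/200$ inner vertices and fewer than $\mu m$ supports. Implicit constants below are absolute.

\smallskip\emph{The frame and the families.}
Every leaf of the tree $T'$ induced by the inner vertices is a support. So the supports and the vertices of degree at least $3$ in $T'$ number at most $2\mu m$. Put them in $R$.

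The other inner vertices have degree $2$ in $T$ and induce at most $2\mu m$ paths. Cut each of these into subpaths of exactly $k$ vertices separated by single vertices, with a remainder of fewer than $k$ vertices. Add the separating vertices and the remainders to $R$. Then $|R|\leq2\mu m(k+1)+m/k\leq2m/k$. Every piece is a single leaf or a path of $k$ vertices, so (F1) holds. Make $R$ into a $k$-frame.

Choose disjoint families $\cP_2$, $\cS$ and $\cG$ of path pieces, with $U+O(k)$, $U+O(k)$ and $\gamma'm+O(k)$ edges respectively. Choose also one leaf $z$. Let $\cP_1$ consist of all other pieces; it has at least $\varepsilon m/600$ $B$-vertices. Take the preliminary labelling of Subsection~\ref{prelim}. Here
$$|W-U|\leq U/100,\qquad |S-2U|\leq U/100.$$

Let $D$ be the set of integers in $(r,m]$ which are congruent to $0$ or $1$ modulo $\lfloor U/100\rfloor$. It has $O(1/\gamma)$ elements. Erase the labels of all pieces that use a difference from $D$.

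\smallskip\emph{Anchors.}
Each path of $\cS\cup\cG$ has $k+1$ edges. Leaving out five edges at each end, we divide the middle $k-9$ edges into \emph{segments}. These have length $2$ for the paths of $\cS$ and length $8$ for those of $\cG$. Let $n$ be the number of short segments and $M$ the number of long ones, so that $\gamma'm/10\leq M\leq\gamma'm/7$.

The ends of the segments are called \emph{anchors}. Along a path of $\cS$ label the anchors with consecutive integers. Along a path of $\cG$ label them with an arithmetic progression of step $3$. We use disjoint intervals for different paths, and these all fit inside $[-7.8U,-7.2U]$.

For $i=1,\ldots,4$ let $J_i$ consist of the integers within $0.1U$ of $-1.5iU$. An edge between $R$ and $J_1$, between $J_i$ and $J_{i+1}$, or between $J_4$ and an anchor has its difference in $\Pi$. Using Observation~\ref{greedy} and avoiding the differences in $D$, label:
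\begin{itemize}
\item the first four vertices at each end of every path of $\cS\cup\cG$, from $J_1,J_2,J_3,J_4$ in this order;
\item the unlabelled members of $\cP_1\cup\cP_2$, with $A$-vertices in $J_1$ and $B$-vertices in $J_2$;
\item finally the leaf $z$, from $J_1$.
\end{itemize}
Only $O(m/k)$ vertices are involved, so this is possible, and we may choose the parity of the difference at $z$. Exactly $8M+2n$ differences are then unused. We choose that parity so that
\begin{equation}\label{parity}
\text{the number of unused odd differences}\equiv3M+n\pmod2.
\end{equation}

\smallskip\emph{Twins and couples.}
A \emph{twin} is a pair $\{b,b+1\}\subset\Pi\setminus D$ with $b$ odd and both elements unused. Let $X$ be the set of unused differences lying in no twin. Then $D\subseteq X$, the size of $X$ is even, and $|X|=O(m/k)$ by (P2). Move twins into $X$ until $|X|=2M$. Exactly $3M+n$ twins remain.

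By (\ref{parity}), $X$ has an even number of odd elements, and hence also an even number of even elements. Pair off consecutive elements within each parity class. As $D\subseteq X$, this splits $X$ into $M$ \emph{couples} $d>d'$ with
$$d\equiv d'\pmod2,\qquad d-d'\leq U/50.$$
Assign one couple to each long segment.

\smallskip\emph{Long segments.}
We label the long segments one by one, each using its couple and three twins. Consider a segment with anchors $x$ and $x-3$ and with couple $d>d'$. Its inner labels $y_1,\ldots,y_7$, listed starting from $x$, will be
\begin{align*}
y_1&=x+a_1, & y_2&\in\{y_1+d,\ y_1-d'\}, & y_3&=y_1+d-d',\\
y_4&=y_3+b, & y_5&=y_4+(b+1), & y_6&=y_5-c,\\
y_7&=y_6-(c+1)=(x-3)+a_2,
\end{align*}
where $\{a_1,a_2\}$, $\{b,b+1\}$ and $\{c,c+1\}$ are twins. With either choice of $y_2$, the two edges at $y_2$ have differences $d$ and $d'$.

The formula $y_7=(x-3)+a_2$ gives $y_1-y_7=3+a_1-a_2\in\{2,4\}$. Decide whether $a_1$ or $a_2$ is the larger so that $y_3-y_7=d-d'+(y_1-y_7)$ equals $4j$ for an integer $j$. Then $1\leq j\leq U/100$, and the two formulas for $y_7$ agree exactly when $c=b+2j$. This decision fixes the parity of $a_1$, and hence that of $y_1$.

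First choose $y_1\in J_4$ of this parity. This determines $a_1,a_2\in\Pi$, as well as $y_3$ and $y_7$. Define $y_2$ as follows.
\begin{itemize}
\item If $d\leq4.5U$, let $y_2=y_1+d$. It lies in $[-6.1U,-1.4U]$.
\item If $4.5U<d\leq7U$, let $y_2=y_1-d'$. It lies in $[-14U,-10U)$.
\item If $d>7U$, let $y_2=y_1+d$. It lies in $(r,m]$, and we require that $y_2\in F$.
\end{itemize}
By (III), applied to $J_4+d$ with shift $1$, there are at least $\beta^2U/11$ candidates for $y_1$ even in the last case. We have $y_7<y_1<y_3$, and $y_2$ lies outside $[y_7,y_3]$, so these four labels are distinct.

They all lie in $(-7.2U,-1.1U)$, or in $[-14U,-10U)$, or in $F\cap(r,m]$. At any time only $O(\gamma'm)$ labels in these sets are in use, and only $O(\gamma'm)$ pairs $\{b,b+1\}\subset\Pi$ with $b$ odd are not available as twins. Each such label or pair excludes $O(1)$ candidates. Since $\gamma'\ll\gamma,\beta$, a suitable $y_1$ exists.

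Next choose an odd $b\in[1.4U,1.6U]$ and put $c=b+2j$. The labels $y_4,y_5,y_6$ lie in $(-5U,-2U)$. They are distinct, since $y_6-y_4=1-2j\neq0$. Of the roughly $U/10$ candidates for $b$, again only $O(\gamma'm)$ lead to a used label or an unavailable twin. So the segment can be completed.

\smallskip\emph{Short segments.}
Exactly $n$ twins $\{b_i,b_i+1\}$ are left, where $b_1<\cdots<b_n$. The short segments have anchors $x_i$ and $x_i+1$, where $x_1>\cdots>x_n$. Give the middle vertex of the $i$-th segment the label $x_i-b_i$. Its two edges then have differences $b_i$ and $b_i+1$.

These labels are distinct by Observation~\ref{sort}. They lie in $(-10U,-8U)$, where no label has been used. We have obtained a proper labelling of $T$ with all labels in $[-14U,\,m+3U+4\eta m]$. This completes the proof of Theorem~\ref{main}.
\qed

\section{Final remarks}
We have not estimated the $o(m)$ term, since Theorem~\ref{KahnTh} is used only qualitatively. The spare labels serve two purposes. They provide the set $F$, and they provide the empty intervals in which the final sorting takes place. In our argument both need a positive proportion of $m$, so a further idea seems necessary even for the following weakening of Conjecture~\ref{GTC}.

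\begin{conjecture}
There is a constant $C$ such that $\gr(T)\leq m+C$ for every tree $T$ with $m$ edges.
\end{conjecture}

A bound of the form $m+m^{1-c}$ with $c>0$ would be a natural intermediate step.

\end{document}
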